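\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}

\title{A Path-Reporting Distance Oracle with Stretch $2k-1$,\\
Size $O(n^{1+1/k})$ and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distance oracle of Thorup and Zwick \cite{TZ01} reports paths of stretch $2k-1$ in a weighted undirected $n$-vertex graph. Its size is $O(kn^{1+1/k})$ and its query time is $O(k)$. Chechik \cite{C15} removed the factor $k$ from both bounds, but her oracle returns only distance estimates. Elkin and Pettie \cite{EP15} obtained a path-reporting oracle of size $O(n^{1+1/k})$, with stretch $O(k)$ and query time $n^{\epsilon}$. For this size, subsequent work reached stretch $12k$ and query time $O(\log\log k)$ \cite{CZ24}.

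We show that path reporting requires no loss in any of the three parameters. For every integer $k\ge 1$ we construct an oracle of size $O(n^{1+1/k})$ that returns, in $O(1)$ worst-case time, the length of a path of stretch at most $2k-1$, and then lists this path in time linear in its number of edges. All hidden constants are absolute. The tradeoff between size and stretch is optimal under Erd\H{o}s's girth conjecture, and the result answers a question of Elkin and Shabat \cite{ES23}. For $k=\log n$ it gives linear size, logarithmic stretch and constant query time.
\end{abstract}

\section{Introduction}

\subsection{Distance Oracles for General Graphs}

Let $G=(V,E)$ be an undirected $n$-vertex graph with positive edge weights. A \emph{distance oracle} with \emph{stretch} $\alpha$ is a data structure that answers a query $(u,v)$ with a number $\delta(u,v)$ between $d_G(u,v)$ and $\alpha\cdot d_G(u,v)$. The oracle is \emph{path-reporting} if it can also list a $u$--$v$ path $\Pi$ of $G$ of length $\delta(u,v)$. Its \emph{size} is measured in words. Its \emph{query time} excludes the $O(|\Pi|)$ time for listing the $|\Pi|$ edges of the path.\footnote{As in \cite{EP15}, reported paths are concatenations of stored paths, and they may visit a vertex more than once. Our oracle computes the exact length of the path before it lists any edge.}

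Thorup and Zwick \cite{TZ01} gave a path-reporting oracle with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$. Its query time was reduced to $O(\log k)$ by Wulff-Nilsen \cite{WN13}, and recently to $O(\log\log k)$ by Chechik and Lifshitz \cite{CL26}. If distance estimates suffice, then the factor $k$ in the size can be avoided. Mendel and Naor \cite{MN06} obtained size $O(n^{1+1/k})$, stretch $O(k)$ and constant query time, and Chechik \cite{C14,C15} improved the stretch to $2k-1$. Under Erd\H{o}s's girth conjecture, stretch $2k-1$ requires $\Omega(n^{1+1/k})$ bits \cite{TZ01}, and $\Omega(n^{1+1/k})$ words if the oracle reports paths \cite{C15}.

Path-reporting oracles of size $O(n^{1+1/k})$ have lagged behind. The main theorem of Elkin and Pettie \cite{EP15} attains this size with stretch $O(k)$ and query time $O(n^\epsilon)$, for any constant $\epsilon>0$ and $\log n/\log\log n\le k\le\log n$. Neiman and Shabat \cite{NS24} obtained stretch $O(k^{4.82})$ with query time $O(\log k)$. Elkin and Shabat \cite{ES23} obtained stretch $(4+\epsilon)k$ with query time $O(\log k)$ for $k\le \log n/(\log\log n\cdot\log\log\log n)$, and stretch $O(k)$ with constant query time for $k=O(\log n/\log\log n)$. For larger $k$ these two oracles exceed the size bound. The best result for all $k$ is that of Chechik and Zhang \cite{CZ24}, who achieved stretch $12k$ with query time $O(\log\log k)$. Elkin and Shabat \cite{ES23} asked whether stretch $2k-1$, size $O(n^{1+1/k})$ and a small query time can be achieved together.

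We answer this question affirmatively. \emph{For every $k\ge1$, every weighted undirected graph has a path-reporting distance oracle with stretch $2k-1$, size $O(n^{1+1/k})$ and query time $O(1)$} (Theorem~\ref{thm:main}). Compared with \cite{CL26}, this saves a factor of $k$ in the size. Compared with \cite{CZ24}, it saves a factor of six in the stretch. It also improves the query time of both. The preprocessing takes expected polynomial time. We have not optimized this time or the hidden constants.

\subsection{An Oracle for a Single Distance Scale}

The exact stretch $2k-1$ comes from an oracle for pairs whose distance lies in $[1,2)$. Clustering with random shifts gives the desired size and stretch for one value of the distance, provided that the step size of the shifts is tuned to that value. Covering $[1,2)$ requires many step sizes, and each of them costs about $n^{1/k}$ words per vertex.

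We show that a vertex has to pay this price for only $O(1)$ step sizes. They are read off a convex function attached to the vertex, and the choice is stable enough that all vertices of a short path agree on a good one. Rounding the step size spoils the stretch only for pairs whose endpoints have very sparse neighborhoods. The shortest path of such a pair can be described in $O(1)$ words, and we serve these pairs by deterministic ball growing.

\subsection{A Reduction to a Constant Number of Scales per Vertex}

Let $\rho(u)$ be the radius at which the ball around $u$ reaches $n^{c}$ vertices, for a small constant $c>0$. We show that only pairs with $d_G(u,v)=\Theta(\rho(u)/k)$ need the single-scale oracle. Each vertex therefore takes part in $O(1)$ copies of it.

Pairs that are much farther apart are served by a variant of the landmark oracle of \cite{EP15}, which has linear size. For pairs that are much closer we use $O(\log k)$ levels, corresponding to smaller and smaller balls. A smaller ball permits a smaller stretch. We spend this saving on contracting the graph, which makes the sizes of the levels decrease geometrically. One lowest common ancestor query selects the level for a given pair.

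\subsection{Related Work}

Several of our tools come from earlier work. Clustering with random shifts is due to Miller, Peng and Xu \cite{MPX13}. It was applied to spanners in \cite{MPVX15,EN17}, and with capped geometric shifts in \cite{FGV21}. Our ball-growing step adapts the spanner construction of Halperin and Zwick \cite{HZ96}. That a constant number of well-chosen tests can suffice for stretch $2k-1$ was shown, for distance estimates, by Chechik \cite{C14}.

Section~\ref{sec:landmark} adapts the oracle of \cite{EP15}, whose exponent $4/3$ and counting argument go back to \cite{Pet09}. Contracting stars of lightest edges to shrink a path-reporting oracle is an idea of Neiman and Shabat \cite{NS24}. Our level selection follows the scheme of Mendel and Naor \cite{MN06}, in which well-padded vertices are removed in rounds.

Path-reporting oracles can also be derived from spanning tree covers \cite{ACEFN20,ES26}. The recent covers of Elkin and Shabat \cite{ES26} have stretch $(2+\epsilon)k$ and consist of $O_\epsilon(n^{1/k}\log^2 n)$ trees.

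\subsection{Structure of the Paper}

Section~\ref{sec:prel} fixes notation. Section~\ref{sec:landmark} describes the landmark oracle, Section~\ref{sec:scale} the single-scale oracle, and Section~\ref{sec:local} the multi-level oracle for nearby pairs. Section~\ref{sec:all} combines the three. Two probabilistic lemmas are proved in Appendix~\ref{sec:missing}.

\section{Preliminaries}\label{sec:prel}

All graphs are undirected and have positive edge weights. Logarithms are base 2, and we write $q=n^{1/k}$. A word holds $\Omega(\log n)$ bits or the length of a path. Lengths can be added, subtracted and compared in constant time. We use static structures of linear size and $O(1)$ worst-case query time for dictionaries \cite{FKS84}, lowest common ancestors \cite{HT84} and level ancestors \cite{BV94}.

For a graph $F$, let $B_F(x,t)$ and $B^\circ_F(x,t)$ be the closed and the open ball of radius $t$ around $x$. For a real $N>1$ put
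\[
\rho^F_N(x)=\min\{t : |B_F(x,t)|\ge N\},
\]
with $\rho^F_N(x)=\infty$ if no such $t$ exists. This radius is positive, and the open ball of this radius has fewer than $N$ vertices. The function $f=\rho^F_N$ is \emph{Lipschitz}, meaning that $f(x)\le f(y)+d_F(x,y)$ for all $x,y$. We omit $F$ when it is clear.

A \emph{partial oracle} for $F$ is a structure that, given $u\ne v$, in $O(1)$ time either fails or returns the length of some $u$--$v$ path $\Pi$ of $F$. In the latter case it can list $\Pi$ in $O(|\Pi|)$ time. We combine $O(1)$ partial oracles by querying all of them and keeping the shortest answer.

To store a family of rooted trees, we keep a dictionary that maps a tree and one of its vertices to the parent edge and the distance to the root. The \emph{route} from $x$ to $y$ through a tree goes from $x$ to the root and then to $y$.

To store the balls $B^\circ(x,f(x))$ of a Lipschitz function $f$, we keep, for each $y$ in the ball of $x$, the distance $d(x,y)$ and the first edge $xx'$ of a shortest $x$--$y$ path. Since $d(x',y)<f(x)-d(x,x')\le f(x')$, the vertex $y$ also lies in the ball of $x'$. So the whole path can be listed. For both trees and balls, the space is linear in the total number of vertices that they contain.

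We also need the distance-preserving oracle of Elkin and Pettie. Break ties between shortest paths consistently, so that two chosen paths are either disjoint or meet in a common subpath.

\begin{theorem}[{\cite[Section 3]{EP15}}]\label{thm:dppro}
Consider a set of vertex pairs in an $n$-vertex graph, with their chosen shortest paths. Let $I$ be the number of pairs of these paths, not necessarily distinct, that share a vertex. There is a partial oracle of size $O(n+I)$ that returns the shortest path for every pair in the set.
\end{theorem}

The bound in \cite{EP15} is stated in terms of the number of paths and of branching events, and two intersecting paths create at most two such events.

\section{A Landmark Oracle of Linear Size}\label{sec:landmark}

In this section $F$ is a connected $n$-vertex graph, $1<N\le n$, and $a\ge2$ is a constant. The oracle serves pairs around which the ball size needs a long distance to grow from $N$ to $N^a$. Put $h=\lceil\log_{4/3}a\rceil$ and $A=24^h$. For $0\le i\le h$ let $M_i=N^{(4/3)^i}$ and $\rho_i=\rho_{M_i}$.

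We build a level for every $i<h$ with $M_i\le n$. Scan the vertices in nondecreasing order of $\rho_i$. Make $x$ an \emph{$i$-landmark} if $B(x,\rho_i(x))$ is disjoint from the corresponding balls of all earlier $i$-landmarks. There are at most $n/M_i$ such landmarks, and the one closest to a vertex $x$, denoted $z_i(x)$, is within distance $2\rho_i(x)$ of it. We store a shortest path forest rooted at the $i$-landmarks.

The \emph{span} of two $i$-landmarks $z,z'$, and of the shortest path between them, is $d(z,z')+\rho_i(z)+\rho_i(z')$. We apply Theorem~\ref{thm:dppro} to all pairs of distinct $i$-landmarks with
\begin{equation}\label{eq:span}
2\,\spn(z,z')<\max\{\rho_{i+1}(z),\rho_{i+1}(z')\}.
\end{equation}

To bound the size, let $\Pi,\Pi'$ be two of these paths that share a vertex, with $\spn(\Pi')\le\spn(\Pi)$. Let $z$ be an endpoint of $\Pi$ with $\rho_{i+1}(z)>2\,\spn(\Pi)$. Every endpoint $y$ of either path satisfies
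\[
d(z,y)+\rho_i(y)\le\spn(\Pi)+\spn(\Pi')<\rho_{i+1}(z).
\]
Hence $B(y,\rho_i(y))\subseteq B^\circ(z,\rho_{i+1}(z))$. The balls of the landmarks are disjoint, so at most $M_{i+1}/M_i=M_i^{1/3}$ landmarks $y$ have this property for a given $z$. The two paths are determined by $z$ and three such landmarks. Thus $I\le(n/M_i)\cdot M_i=n$, and each level has size $O(n)$.

Given $(u,v)$, the query algorithm tries every level. Level $i$ succeeds if $z=z_i(u)$ and $z'=z_i(v)$ coincide or form a stored pair. In this case it offers the path from $u$ through $z$ and $z'$ to $v$.

For the analysis, let $\lambda_i=d(u,v)+\rho_i(u)$, and suppose that $\rho_{N^a}(u)\ge A\lambda_0$. If $\rho_{i+1}(u)\le22\lambda_i$, then $\lambda_{i+1}\le23\lambda_i$. This cannot happen for all $i<h$, since it would give $\rho_{N^a}(u)\le\lambda_h<A\lambda_0$. Let $i$ be the first index with $\rho_{i+1}(u)>22\lambda_i$. Then $\lambda_i\le23^{h-1}\lambda_0$ is finite, so level $i$ exists.

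As $\rho_i(v)\le\lambda_i$, both $d(u,z)$ and $d(v,z')$ are at most $2\lambda_i$. Moreover,
\[
d(z,z')\le 2\rho_i(u)+d(u,v)+2\lambda_i\le4\lambda_i,\qquad \rho_i(z),\rho_i(z')\le3\lambda_i .
\]
So the span is at most $10\lambda_i$, whereas $\rho_{i+1}(z)\ge\rho_{i+1}(u)-2\lambda_i>20\lambda_i$. Hence \eqref{eq:span} holds, and level $i$ offers a path of length at most $8\lambda_i\le A\lambda_0$. We have proved the following.

\begin{theorem}\label{thm:landmark}
For every constant $a\ge2$ there is a constant $A=A(a)\ge2$ with the following property. For every connected $n$-vertex graph and every $1<N\le n$ there is a partial oracle of size $O(n)$ that returns a path of length at most $A\lambda$, where $\lambda=d(u,v)+\rho_N(u)$, whenever $\rho_{N^a}(u)\ge A\lambda$. The same guarantee holds with the roles of $u$ and $v$ exchanged.
\end{theorem}

\section{An Oracle for a Single Distance Scale}\label{sec:scale}

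In this section $2\le k\le\log n$, so $q\ge2$. The graph $F$ has $n'\le n$ vertices and need not be connected. We build a partial oracle of expected size $O(n'q)$ that has stretch $2k-1$ on all pairs with $1\le d_F(u,v)<2$.

\subsection{The Construction}

The choice of parameters depends on how $k$ compares with $q$.
\begin{itemize}
\item In the \emph{exact regime}, $k-1\le4q$, we set $K=k-1$ and $\eta=1/K$.
\item In the \emph{slack regime}, $k-1>4q$, we set $\eta=1/q$ and $K=\lfloor(k-1)/(1+\eta)\rfloor$.
\end{itemize}
Let $Q=n^{1/(K+1)}$. In the exact regime $Q=q$. In the slack regime $K\ge 8q/3-1\ge q$, and $k/(K+1)\le(1+1/q)^2\le1+3/q$. Thus in both regimes
\[
1/K\le\eta\le1,\qquad 1/\eta\le4q,\qquad q\le Q=O(q).
\]

Every vertex $c$ independently draws a \emph{rank} $\ell(c)\in\{0,\dots,K\}$ with $\Prob(\ell(c)\ge j)=Q^{-j}$. For a \emph{slope} $\sigma\in[0,2]$ define
\[
\val_\sigma(c,x)=\sigma\ell(c)-d_F(x,c),\qquad m_x(\sigma)=\max_c\,\val_\sigma(c,x).
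\]
Note that $|m_x(\sigma)-m_y(\sigma)|\le d_F(x,y)$. The \emph{winner} $c_\sigma(x)$ is the maximizer with the smallest name. A vertex $c$ is a \emph{contender} at $x$ for $\sigma$ if $\val_\sigma(c,x)>m_x(\sigma)-\sigma$.

If $c$ wins at $x$, then it wins at every vertex $y$ on a shortest $x$--$c$ path. Indeed, in passing from $x$ to $y$ the value of $c$ grows by $d_F(x,y)$, and no other value grows by more.

Next we choose the slopes for which a vertex keeps its contenders. Call a function $m:[0,2]\to\mathbb{R}$ a \emph{profile} if $m(0)=0$ and $0\le m(\sigma')-m(\sigma)\le K(\sigma'-\sigma)$ for all $\sigma\le\sigma'$. Each $m_x$ is a profile, and so is the maximum of two profiles.

\begin{definition}
For a profile $m$, let
\[
\varphi(m)=2-m(2)/K,\qquad \mu(m)=m(\varphi(m))/K,\qquad \gamma(m)=\mu(m)+8\eta .
\]
For $a\ge1$, let $g_a(m)$ be the largest number of the form $2^i$, $i\in\mathbb{Z}$, that is at most $\gamma(m)/a$. Let $\Sigma_a(m)$ be the set of multiples $\sigma\in[1,2]$ of $g_a(m)$ with $|\sigma-\varphi(m)|\le a\gamma(m)$.
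\end{definition}

Both $\varphi(m)$ and $\mu(m)$ lie in $[0,2]$, and $|\Sigma_a(m)|\le4a^2+1$. The sets $\Sigma_a$ are stable in the following sense.

\begin{lemma}\label{lm:stable}
If two profiles $m,m'$ differ by at most $2$ at every point, then $|\varphi(m)-\varphi(m')|\le2\eta$, and $\Sigma_a(m)\subseteq\Sigma_{3a}(m')$ for every $a\ge1$.
\end{lemma}

\begin{proof}
Use primes for the parameters of $m'$. We have $|\varphi-\varphi'|\le2/K\le2\eta\le\gamma/4$, and
$|\mu-\mu'|\le2/K+|\varphi-\varphi'|\le4\eta\le\gamma/2$.
So $\gamma/2\le\gamma'\le3\gamma/2$. It follows that $\gamma'/(3a)\le\gamma/a$, so $g_a(m)$ is a multiple of $g_{3a}(m')$. Finally, every $\sigma\in\Sigma_a(m)$ satisfies $|\sigma-\varphi'|\le(a+1/4)\gamma\le3a\gamma'$.
\end{proof}

Put $\Sigma(x)=\{2\}\cup\Sigma_{96}(m_x)$. Since $\gamma(m_x)/96\ge\eta/12$, all these sets lie in one grid $\cG$, which consists of the multiples in $[1,2]$ of the largest power of two not exceeding $\eta/12$. Note that $|\cG|=O(1/\eta)=O(q)$.

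For $\sigma\in\cG$ and a vertex $c$ that wins somewhere for $\sigma$, let
\[
C(\sigma,c)=\{x: c_\sigma(x)=c\}\ \cup\ \{x:\sigma\in\Sigma(x)\text{ and $c$ is a contender at $x$ for }\sigma\}.
\]
We store a shortest path tree $T(\sigma,c)$, rooted at $c$, of the component of $c$ in the subgraph induced by $C(\sigma,c)$. The trees $T(\sigma,c_\sigma(x))$ with $\sigma\in\Sigma(x)$ are the \emph{home trees} of $x$. In the exact regime, Section~\ref{sec:tight} will give each vertex at most seven further home trees.

\subsection{The Query Algorithm}

Given $(u,v)$, the algorithm checks which home trees of $u$ contain $v$, and which home trees of $v$ contain $u$. It returns the shortest of the resulting routes. This takes $O(1)$ dictionary lookups.

\subsection{The Stretch Analysis}

Fix a pair $u,v$ with $d=d_F(u,v)\in[1,2)$, and a shortest $u$--$v$ path $P$. Let $\bar m=\max\{m_u,m_v\}$. Write $\varphi,\mu,\gamma$ for the parameters of $\bar m$, and let $g=g_{32}(\bar m)$.

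For a slope $\sigma$, take an endpoint that attains $\bar m(\sigma)$. Let $\ell_\sigma$ be the rank of its winner, and let $D_\sigma$ be the distance from this endpoint to its winner. Then
\begin{equation}\label{eq:D}
D_\sigma=\sigma\ell_\sigma-\bar m(\sigma),\qquad
\bar m(\sigma')\ge\bar m(\sigma)+(\sigma'-\sigma)\ell_\sigma\quad\text{for all }\sigma'\in[0,2].
\end{equation}
The inequality follows by evaluating the same winner at slope $\sigma'$.

\begin{lemma}\label{lm:test}
If $\sigma\in\{2\}\cup\Sigma_{32}(\bar m)$ and $\sigma>d$, then the query returns a path of length at most $2D_\sigma+d$.
\end{lemma}

\begin{proof}
For $x\in P$, the profiles $m_x$ and $\bar m$ differ by at most $d<2$ at every point. By Lemma~\ref{lm:stable}, $\sigma\in\Sigma(x)$. Suppose that the chosen endpoint is $u$, and let $c=c_\sigma(u)$. For $x\in P$,
\[
\val_\sigma(c,x)\ \ge\ m_u(\sigma)-d_F(u,x)\ \ge\ m_v(\sigma)-d_F(u,x)\ \ge\ m_x(\sigma)-d\ >\ m_x(\sigma)-\sigma .
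\]
So $C(\sigma,c)$ contains $P$. It also contains a shortest $u$--$c$ path. Hence $T(\sigma,c)$, which is a home tree of $u$, contains $u$ at distance $D_\sigma$ from the root and $v$ at distance at most $D_\sigma+d$.
\end{proof}

It therefore suffices to find a slope as in the lemma with $D_\sigma\le(k-1)d$. We first show that for every $\sigma\in[1,2]$,
\begin{equation}\label{eq:gain}
D_\sigma\ \le\ K\sigma-\max\{\bar m(\sigma),\ K(\varphi-\sigma)\}.
\end{equation}
The bound $D_\sigma\le K\sigma-\bar m(\sigma)$ is immediate from \eqref{eq:D}. For the other bound we may assume that $\sigma<\varphi$. Taking $\sigma'=2$ in \eqref{eq:D} gives $K(2-\varphi)\ge(2-\sigma)\ell_\sigma$, that is, $(2-\sigma)(K-\ell_\sigma)\ge K(\varphi-\sigma)$. Since $0<2-\sigma\le1\le\sigma$, we get $\sigma(K-\ell_\sigma)\ge K(\varphi-\sigma)$. Hence $D_\sigma\le\sigma\ell_\sigma\le K\sigma-K(\varphi-\sigma)$, which proves \eqref{eq:gain}.

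There are three cases.

\medskip\noindent\textbf{Case 1: $d\ge\varphi$.}
Take $\sigma=2$. Then $D_2\le2K-\bar m(2)=K\varphi\le Kd$.

\medskip\noindent\textbf{Case 2: $d<\varphi-3\gamma$.}
Let $\sigma$ be the largest multiple of $g$ that is at most $\varphi-2\gamma$. Then $\sigma>\varphi-3\gamma>d$ and $\sigma\in\Sigma_{32}(\bar m)$. Taking $\sigma'=\varphi$ in \eqref{eq:D} gives $K\mu\ge2\gamma\ell_\sigma$, so $\ell_\sigma\le K/2$. Therefore $D_\sigma\le\sigma K/2\le K\le Kd$.

\medskip\noindent\textbf{Case 3: $\varphi-3\gamma\le d<\varphi$.}
Let $\sigma$ be the smallest multiple of $g$ that exceeds $d$. As $\gamma\le10$, the number $2$ is a multiple of $g$, so $\sigma\le2$. Also $|\sigma-\varphi|\le3\gamma$, and hence $\sigma\in\Sigma_{32}(\bar m)$. If $\bar m(\sigma)\ge Kg$ or $\varphi-\sigma\ge g$, then \eqref{eq:gain} gives $D_\sigma\le K(\sigma-g)\le Kd$.

Suppose instead that $\bar m(\sigma)<Kg$ and $\varphi-\sigma<g$. Since $\bar m$ is a profile,
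\[
\mu\le\bar m(\sigma)/K+\max\{0,\varphi-\sigma\}<2g .
\]
Thus $32g\le\gamma<2g+8\eta$, and so $g<\eta/3$. In the slack regime this is enough, because
\[
D_\sigma\le K\sigma\le K(d+\eta)\le K(1+\eta)d\le(k-1)d .
\]

In the exact regime we have $\bar m(\sigma)<1/3$ and $0<\varphi-d<2g<1/K$. Let $r_j(x)$ be the distance from $x$ to the closest vertex of rank at least $j$, or $\infty$ if there is none. For $x\in\{u,v\}$ we have $\sigma-r_1(x)\le\bar m(\sigma)<1/3$ and $2K-r_K(x)\le\bar m(2)=K(2-\varphi)$. By Lemma~\ref{lm:stable}, also $|\varphi(m_x)-\varphi|\le2/K$. Consequently, both endpoints $x$ satisfy
\begin{equation}\label{eq:tight}
r_1(x)>d/2,\qquad r_K(x)>Kd,\qquad |\varphi(m_x)-d|<3/K .
\end{equation}
Call a pair at distance $d\in[1,2)$ \emph{tight} if both its endpoints satisfy \eqref{eq:tight}. It remains to serve the tight pairs in the exact regime.

\subsection{The Tight Pairs}\label{sec:tight}

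Here $K=k-1$ and $Q=q$. The ball $B^\circ(x,r_j(x))$ contains only vertices that precede, in order of distance from $x$, the first vertex of rank at least $j$. Its expected size is therefore at most $q^j$. We store the balls $B^\circ(x,r_1(x))$. We also put $X(x)=|B^\circ(x,r_K(x))|/q^K$, so that $\E X(x)\le1$.

A shortest path of a tight pair $u,v$ can now be described in $O(1)$ words. It has an edge $yz$ with $d_F(u,y)\le d/2<d_F(u,z)$. By \eqref{eq:tight}, $y$ lies in the stored ball of $u$, and $z$ lies in the stored ball of $v$. So it suffices to record $u$, $v$ and this edge. We may therefore store trees whose edges are tight pairs, at $O(1)$ words per edge, and still list routes in linear time.

For $0\le i<K$, let $\Gamma_i$ be the graph whose edges are the tight pairs with distance in $[1+i/K,\,1+(i+1)/K)$, and whose vertices are their endpoints. By \eqref{eq:tight}, a vertex belongs to at most seven of these graphs. We process each $\Gamma_i$ by repeating the following step while it has an edge.

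Choose a \emph{longest} remaining edge, of length $d^*$, and let $c$ be one of its endpoints. Let $Y_j$ be the set of vertices within $j$ hops of $c$ in the remaining graph. Find an index $0\le j\le K-1$ with
\begin{equation}\label{eq:grow}
|Y_{j+1}|\le q\cdot\max\{|Y_j|,X(c)\}.
\end{equation}
Store a breadth-first tree of $Y_{j+1}$ rooted at $c$, make it a home tree of every vertex of $Y_j$, and delete $Y_j$ from $\Gamma_i$.

Such an index exists. Otherwise $|Y_1|>qX(c)$, and $|Y_{j+1}|>q|Y_j|$ for all $j<K$, so $|Y_K|>q^KX(c)$. But every vertex of $Y_K$ is within distance $Kd^*<r_K(c)$ of $c$, so $|Y_K|\le q^KX(c)$.

Now consider an edge $uv$ of $\Gamma_i$, of length $d$, and the first step that deletes one of its endpoints, say $u$. Then $u\in Y_j$ and $v\in Y_{j+1}$, so $v$ lies in a home tree of $u$. The route through this tree uses at most $2K-1$ tight pairs, each of length less than $d+1/K$. Its length is at most $(2K-1)d+2\le(2K+1)d=(2k-1)d$.

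\subsection{The Size of the Oracle}

The balls of Section~\ref{sec:tight} have expected total size at most $n'q$. The sets $Y_j$ deleted from one graph $\Gamma_i$ are disjoint, and each contains its center. By \eqref{eq:grow}, the trees for tight pairs have total size at most $7q\,(n'+\sum_cX(c))$, which is at most $14n'q$ in expectation.

The sets $\{x:c_\sigma(x)=c\}$ have total size $n'|\cG|=O(n'q)$. The rest of the sets $C(\sigma,c)$ is bounded by the next lemma. It needs some care, because the choice of $\Sigma(x)$ depends on the ranks. The proof is in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lm:contenders}
For every vertex $x$, the expected number of pairs $(\sigma,c)$ such that $\sigma\in\Sigma(x)$ and $c$ is a contender at $x$ for $\sigma$ is $O(Q)$.
\end{lemma}

After rescaling the weights we obtain the following result.

\begin{theorem}\label{thm:scale}
Let $2\le k\le\log n$ and $t>0$. Every graph with $n'\le n$ vertices has a partial oracle of expected size $O(n'\cdot n^{1/k})$ that returns a path of stretch at most $2k-1$ for every pair at distance in $[t,2t)$.
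\end{theorem}

\section{A Multi-Level Oracle for Nearby Pairs}\label{sec:local}

Let $A=A(12)$ be the constant of Theorem~\ref{thm:landmark}, and let $\theta=1/(256(A+1))$. In this section $G$ is a connected $n$-vertex graph, and $1/\theta\le k\le\log n$. Let $S\ge0$ be the largest integer with $12^S\le\theta k$. For $0\le s\le S$ put
\[
N_s=q^{12^{S-s}},\qquad \kappa_s=\frac{k}{(A+1)\,6^s}.
\]
Then $n^{\theta/12}<N_0\le n^\theta$, $N_s=N_{s+1}^{12}$ for $s<S$, and $N_S=q$. Since $\kappa_0=256\,\theta k\ge256\cdot12^S$, we also have
\begin{equation}\label{eq:kappa}
\kappa_s\ge256\cdot2^s\cdot12^{S-s}.
\end{equation}

\subsection{The Construction}

The oracle consists of a sequence of contracted graphs, a family of trees in each of them, and a structure that selects a level.

\paragraph{Contractions.}
Let $F$ be a connected graph with $n'\ge2$ vertices. Every vertex $x$ picks a lightest incident edge, leading to a neighbor $p(x)$. Color the vertices red or blue, independently and uniformly. In expectation, $n'/4$ vertices $x$ are red and have $p(x)$ blue. Hence for some coloring we can select exactly $\lceil n'/4\rceil$ such vertices. Let $V'$ be the set of unselected vertices, and redefine $p(x)=x$ for $x\in V'$.

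The graph $F'$ has vertex set $V'$. For every edge $xy$ of $F$ with $p(x)\ne p(y)$, it has an edge $p(x)p(y)$. This edge \emph{represents} the path $p(x),x,y,p(y)$, and its weight is the length of that path, which is at most three times the weight of $xy$. Thus $F'$ is connected, and
\begin{equation}\label{eq:contract}
\begin{gathered}
d_F\le d_{F'}\ \text{ on }V',\qquad d_{F'}(p(x),p(y))\le3\,d_F(x,y),\\
d_F(x,p(x))\le d_F(x,y)\ \text{ for }x\ne y .
\end{gathered}
\end{equation}
The last inequality holds because $xp(x)$ is a lightest edge at $x$ whenever $p(x)\ne x$.

Put $G_0=G$ and $G_{s+1}=G_s'$ for $s<S$. The vertex set $V_s$ of $G_s$ satisfies $n/2^s\le|V_s|\le(3/4)^sn$. In particular, $|V_s|\ge n/\log n\ge n^\theta\ge N_s$. For $x\in V$ let $x_0=x$ and $x_{s+1}=p(x_s)$.

Recursively, each edge of $G_s$ represents a path of $G$ of the same length. The \emph{climb} of $x$ to level $s$ is the concatenation of the paths represented by the edges $x_ix_{i+1}$ with $i<s$ and $x_i\ne x_{i+1}$. By induction on $s$, every edge of $G_s$ has an \emph{underlying} edge $yz$ of $G$ with the following property: the represented path consists of the reversed climb of $y$ to level $s$, the edge $yz$, and the climb of $z$ to level $s$.

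We do not store the graphs $G_s$. Whenever a structure below stores an edge of $G_s$, it also stores the underlying edge. For each $x\in V_i\setminus V_{i+1}$ we store $i$, $p(x)$ and the underlying edge of $xp(x)$. Represented paths and climbs can then be listed recursively in linear time, since the expansion of each contracted edge outputs its own underlying edge.

Every vertex also stores the length of its climb to level $S$. The length of the climb of $x$ to level $s$ is the difference of the values at $x$ and $x_s$. Finally, we store the forest with nodes $(x,s)$, $x\in V_s$, in which the parent of $(x,s)$ is $(p(x),s+1)$. It has at most $4n$ nodes. Ancestor queries in it return $x_s$ in $O(1)$ time, and also the least $j$ with $u_j=v_j$.

\paragraph{Trees.}
The following lemma, proved in Appendix~\ref{sec:missing}, provides a cover whose scale adapts to the local density.

\begin{lemma}\label{lm:cover}
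Let $F$ be connected, $1<N\le|V(F)|$ and $\kappa\ge64$. Write $\rho=\rho^F_N$ and $U(x)=B_F(x,\rho(x)/\kappa)$. There is a random family of rooted trees, each a subgraph of $F$, such that for every vertex $x$:
\begin{enumerate}
\item[(a)] some tree contains all of $U(x)$;
\item[(b)] if $x$ and $y$ lie in a common tree, then the route from $x$ to $y$ through it is shorter than $\rho(x)$;
\item[(c)] the number $\nu(x)$ of trees that meet $U(x)$ satisfies $\E\,\nu(x)\le N^{128/\kappa}(1+1/N)$.
\end{enumerate}
Properties (a) and (b) hold for every outcome.
\end{lemma}

Independently for each $s$, apply the lemma to $G_s$ with $N_s$ and $\kappa_s$, and store the resulting family $\cT_s$. Denote the corresponding functions by $\rho^{(s)}$, $U_s$ and $\nu_s$. For $s<S$ we also store the oracle of Theorem~\ref{thm:landmark} for $G_s$, with $N=N_{s+1}$ and $a=12$. In $G_S$ we store the balls $B^\circ(x,\rho^{(S)}(x))$.

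\paragraph{Level selection.}
We proceed in rounds. Initially all vertices of $G$ are active. In a round we order each family $\cT_s$ uniformly at random, independently of everything else. Each active vertex $x$ receives a string of $S+1$ symbols, in which symbol $s$ is the first tree of $\cT_s$ that contains $x_s$. We store the compressed trie of these strings, prepared for lowest common ancestor queries. Each trie node records the length and the last symbol of its prefix.

An active vertex $x$ is \emph{settled} in the round if, for every $s$, the first tree of $\cT_s$ that meets $U_s(x_s)$ contains all of $U_s(x_s)$. In that case every active $y$ satisfies
\begin{equation}\label{eq:settled}
y_s\in U_s(x_s)\ \Longrightarrow\ \text{the strings of $x$ and $y$ agree in symbol $s$}.
\end{equation}
Settled vertices become inactive at the end of the round. Each vertex keeps an array of pointers to its trie leaves, one for each round in which it was active.

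\subsection{The Query Algorithm}

Given $u\ne v$, take the last round in which both were active. One of them, say $u$, was settled in this round. A lowest common ancestor query gives the largest $s\in\{-1,\dots,S\}$ such that their strings agree in symbols $0,\dots,s$. If $s=-1$, the query fails. Otherwise we also obtain a tree $T\in\cT_s$ that contains $u_s$ and $v_s$.

If $u_s=v_s$, we return the climbs of $u$ and $v$ to the least level $j$ with $u_j=v_j$. If $u_s\ne v_s$, we find a $u_s$--$v_s$ path in $G_s$ as follows.
\begin{itemize}
\item For $s=S$ we take a shortest path. It is available because $v_S$ lies in the stored ball of $u_S$, by Lemma~\ref{lm:cover}(b).
\item For $s<S$ we take the shorter of the route through $T$ and the answer of the landmark oracle of $G_s$, if there is one.
\end{itemize}
We return the path of $G$ that it represents, extended by the climbs of $u$ and $v$ to level $s$. In all cases the length is computed in $O(1)$ time.

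\subsection{The Stretch Analysis}

Let $d=d_G(u,v)$ and $d_i=d_{G_i}(u_i,v_i)$. By \eqref{eq:contract}, $d_i\le3^id$. If $u_i\ne v_i$, then each of the steps from $u_i$ to $u_{i+1}$ and from $v_i$ to $v_{i+1}$ has length at most $d_i$. So if $u_i\ne v_i$ for all $i<j$, the two climbs to level $j$ have total length at most $2\sum_{i<j}3^id\le3^jd$.

If $u_s=v_s$ or $s=S$, the returned path therefore has length at most $2\cdot3^Sd\le kd$.

If $s<S$, the strings differ in symbol $s+1$. By \eqref{eq:settled},
\begin{equation}\label{eq:fail}
\rho^{(s+1)}(u_{s+1})<\kappa_{s+1}d_{s+1}.
\end{equation}
For $s=-1$ this says that $\rho^G_{N_0}(u)<\kappa_0d$. Then $\rho^G_{N_0}$ is at most $(\kappa_0+1)d\le kd$ at both endpoints.

It remains to consider $0\le s<S$ and $u_s\ne v_s$. By \eqref{eq:fail}, at least $N_{s+1}$ vertices are within distance $\kappa_{s+1}d_{s+1}$ of $u_{s+1}$ in $G_{s+1}$. By \eqref{eq:contract}, all of them are within distance $(3\kappa_{s+1}+1)d_s$ of $u_s$ in $G_s$. Hence
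\[
\lambda:=d_s+\rho^{G_s}_{N_{s+1}}(u_s)\ \le\ (\kappa_s/2+2)\,d_s\ \le\ \kappa_sd_s .
\]
If $\rho^{(s)}(u_s)\ge A\lambda$, then the landmark oracle returns a path of length at most $A\lambda$, since $N_s=N_{s+1}^{12}$. If $\rho^{(s)}(u_s)<A\lambda$, then the route through $T$ is shorter than $A\lambda$, by Lemma~\ref{lm:cover}(b). Including the climbs, the returned path has length at most
\[
A\kappa_sd_s+3^sd\ \le\ (A+1)\kappa_s3^sd\ =\ kd/2^s\ \le\ kd .
\]

\subsection{The Size of the Oracle}

By \eqref{eq:kappa} and Lemma~\ref{lm:cover}(c),
\[
\E\,\nu_s(x)\le q^{2^{-s-1}}(1+1/N_s)\qquad\text{for all }x\in V_s .
\]
So $\cT_s$ has expected size $O(|V_s|q)$. The landmark oracle of $G_s$ has size $O(|V_s|)$, and the balls in $G_S$ have total size at most $|V_S|q$. As $\sum_s|V_s|\le4n$, these parts and the contraction data take $O(nq)$ words in expectation.

A round takes $O(1)$ words per active vertex. Fix the families $\cT_s$. By Lemma~\ref{lm:cover}(a), an active vertex $x$ is settled in a given round with probability at least $1/\prod_s\nu_s(x_s)$. So it is active for at most $\prod_s\nu_s(x_s)$ rounds in expectation. The families are independent, and $N_s\ge2^{12^{S-s}}$. Hence
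\[
\E\prod_{s=0}^S\nu_s(x_s)\ \le\ q^{\sum_s2^{-s-1}}\prod_{s=0}^S(1+1/N_s)\ =\ O(q).
\]
This completes the proof of the next theorem.

\begin{theorem}\label{thm:local}
There is an absolute constant $\theta\in(0,1)$ with the following property. For every connected $n$-vertex graph $G$ and every integer $k$ with $1/\theta\le k\le\log n$, there are a number $N_0\in(n^{\theta/12},n^\theta]$ and a partial oracle of expected size $O(n^{1+1/k})$ such that, for every pair $u\ne v$ at distance $d$, either the oracle returns a path of length at most $kd$, or $\rho_{N_0}(u),\rho_{N_0}(v)\le kd$.
\end{theorem}

\section{An Oracle for All Pairs}\label{sec:all}

Let $\theta$ be as in Theorem~\ref{thm:local}. Put $a=24/\theta$, let $A'=A(a)$ be the constant of Theorem~\ref{thm:landmark}, and let $k_0=\max\{1/\theta,2A'\}$. These are absolute constants.

We treat each connected component separately, so assume that $G$ is connected and $n\ge2$. If $k>\log n$, we replace $k$ by $\lfloor\log n\rfloor$. This only decreases the stretch, and it gives $n^{1/k}\le4$. If now $k<k_0$, then the oracle of Thorup and Zwick \cite{TZ01}, with size $O(kn^{1+1/k})$ and query time $O(k)$, already has the required parameters. So assume that $k_0\le k\le\log n$.

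Let $N_0$ be given by Theorem~\ref{thm:local}, and write $\rho=\rho^G_{N_0}$. The oracle has three parts.
\begin{enumerate}
\item The partial oracle of Theorem~\ref{thm:local}.
\item The partial oracle of Theorem~\ref{thm:landmark} for $G$, with parameters $N_0$ and $a$.
\item For every $t=2^i$, $i\in\mathbb{Z}$, for which the set
\[
W_t=\{x\in V:\ kt/(2A')\le\rho(x)\le4kt\}
\]
is nonempty, the partial oracle of Theorem~\ref{thm:scale} for the induced subgraph $G[W_t]$ and the scale $t$.
\end{enumerate}
A vertex belongs to at most $\log(8A')+1=O(1)$ of the sets $W_t$, and it keeps a list of them. The expected size of the third part is thus $\sum_tO(|W_t|q)=O(nq)$. The first two parts obey the same bound.

Given $u\ne v$, we query the first two parts, and the oracles of all sets $W_t$ that contain both vertices. We return the shortest answer. This takes $O(1)$ time.

To bound the stretch, let $d=d_G(u,v)$. If the first part does not return a path of length at most $kd$, then $\rho(u)\le kd$. We distinguish two cases.

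Suppose first that $\rho(u)\le kd/A'$. Since $N_0^a>n$, we have $\rho_{N_0^a}(u)=\infty$, so the hypothesis of Theorem~\ref{thm:landmark} holds. The second part returns a path of length at most
\[
A'(d+\rho(u))\le(A'+k)\,d\le(2k-1)\,d .
\]

Now suppose that $kd/A'<\rho(u)\le kd$. Let $t$ be the power of two with $t\le d<2t$. Every vertex $x$ on a shortest $u$--$v$ path satisfies $|\rho(x)-\rho(u)|\le d$. As $k\ge2A'$, it follows that
\[
\frac{kt}{2A'}\ \le\ \frac{kd}{A'}-d\ \le\ \rho(x)\ \le\ (k+1)\,d\ \le\ 4kt .
\]
So the whole path lies in $G[W_t]$, and the distance between $u$ and $v$ in this subgraph is $d$. By Theorem~\ref{thm:scale}, the third part returns a path of length at most $(2k-1)d$.

The stretch and query time guarantees hold for every outcome of the random choices. Only the size is random. By Markov's inequality, an expected constant number of repetitions yields an oracle whose size is at most twice the bound on its expectation. With real arithmetic, each repetition takes expected polynomial time. We have proved our main result.

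\begin{theorem}\label{thm:main}
For every undirected $n$-vertex graph $G$ with positive edge weights and every integer $k\ge1$, there is a path-reporting distance oracle of size $O(n^{1+1/k})$ with the following guarantee. Given two vertices $u,v$ in the same component, it returns in $O(1)$ worst-case time the length $\delta(u,v)\le(2k-1)\,d_G(u,v)$ of a $u$--$v$ path $\Pi$ of $G$, and it lists $\Pi$ in $O(|\Pi|)$ additional time. The hidden constants do not depend on $k$, $n$ or the weights.
\end{theorem}

Taking $k=\lceil\log n\rceil$ gives the sparsest point of the tradeoff.

\begin{corollary}
Every undirected $n$-vertex graph with positive edge weights has a path-reporting distance oracle with size $O(n)$, stretch $O(\log n)$ and query time $O(1)$.
\end{corollary}

\appendix
\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lm:contenders}]
The expected number of vertices of rank $K$ is $n'Q^{-K}\le Q$, and $|\Sigma(x)|=O(1)$ for every outcome. So the pairs $(\sigma,c)$ with $\ell(c)=K$ contribute $O(Q)$.

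Consider a triple $(\ell,\sigma,c)$, where $\ell$ is an assignment of ranks under which $\ell(c)<K$, $\sigma\in\Sigma(x)$, and $c$ is a contender at $x$ for $\sigma$. Let $\ell'$ be obtained from $\ell$ by raising the rank of $c$ by one, and let $m'_x$ be the profile of $x$ under $\ell'$. The map $(\ell,\sigma,c)\mapsto(\ell',\sigma,c)$ is injective, and $\Prob(\ell)\le Q\cdot\Prob(\ell')$.

Raising the rank adds $\sigma$ to $\val_\sigma(c,x)$ and leaves the values of the other vertices unchanged. Since $c$ was a contender, it is the winner at $x$ for $\sigma$ under $\ell'$. Moreover, $0\le m'_x-m_x\le2$ on $[0,2]$. By Lemma~\ref{lm:stable}, $\sigma\in\{2\}\cup\Sigma_{288}(m'_x)$.

Thus a given $\ell'$ appears in only $O(1)$ image triples: there are $O(1)$ choices for $\sigma$, and $\sigma$ determines $c$. The sum of $\Prob(\ell)$ over all triples is therefore at most $O(Q)\cdot\sum_{\ell'}\Prob(\ell')=O(Q)$. This sum is the expected number of pairs with $\ell(c)<K$.
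\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:cover}]
Give each edge $yz$ of weight $w(yz)$ the \emph{modified} weight $w(yz)/\min\{\rho(y),\rho(z)\}$. Let $\tilde d$ be the resulting metric, and put $\delta=2/\kappa\le1/32$. We use two facts.

First, a path that starts at $x$ and has modified length $\tau<1/2$ has original length $L<\rho(x)$. Indeed, $\rho\le\rho(x)+L$ at all its vertices, so $L\le\tau(\rho(x)+L)$. In particular, fewer than $N$ vertices $c$ satisfy $\tilde d(x,c)<1/2$.

Second, $\tilde d(x,y)\le\delta$ for every $y\in U(x)$. This holds because a shortest $x$--$y$ path has length at most $\rho(x)/\kappa$, and $\rho\ge\rho(x)/2$ at all its vertices.

Let $\beta=16\ln N$. Each vertex $c$ independently draws an exponential random variable with rate $\beta$. Let $\xi(c)$ be the minimum of this variable and $1/8$. Then $\Prob(\xi(c)=1/8)=N^{-2}$. Define
\[
f(x)=\max_c\,\bigl(\xi(c)-\tilde d(x,c)\bigr)\ge0,\qquad
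C(c)=\{x:\ \xi(c)-\tilde d(x,c)\ge f(x)-2\delta\}.
\]
The function $f$ is Lipschitz with respect to $\tilde d$. Hence, if $x\in C(c)$, then every $\tilde d$-shortest path from $x$ to $c$ lies in $C(c)$. For each nonempty $C(c)$ we take a $\tilde d$-shortest path tree rooted at $c$ with vertex set $C(c)$.

For (a), let $c$ attain $f(x)$. Every $y\in U(x)$ satisfies $\xi(c)-\tilde d(y,c)\ge f(x)-\delta\ge f(y)-2\delta$, so $y\in C(c)$.

For (b), every vertex of $C(c)$ is within modified distance $1/8+2\delta\le3/16$ of $c$. A route through the tree thus has modified length at most $3/8$, and the first fact applies.

For (c), suppose that $C(c)$ meets $U(x)$. Then $\xi(c)-\tilde d(x,c)\ge f(x)-4\delta$. This forces $\tilde d(x,c)\le1/4$, which leaves a fixed set of fewer than $N$ candidates $c$. It also forces $\xi(c)\ge Z_c-4\delta$, where
\[
Z_c=\tilde d(x,c)+\max_{c'\ne c}\,\bigl(\xi(c')-\tilde d(x,c')\bigr)
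\]
is independent of $\xi(c)$. For every real $z$,
\[
\Prob(\xi(c)\ge z-4\delta)\ \le\ e^{4\delta\beta}\bigl(\Prob(\xi(c)>z)+N^{-2}\bigr).
\]
To see this, note that the left side is at most $e^{4\delta\beta}\min\{1,e^{-\beta z}\}$. The minimum equals $\Prob(\xi(c)>z)$ for $z<1/8$, and it is at most $N^{-2}$ for $z\ge1/8$.

The event $\xi(c)>Z_c$ says that $c$ is the unique maximizer in the definition of $f(x)$, so these events are disjoint. Conditioning on $Z_c$ and summing over the candidates gives
\[
\E\,\nu(x)\ \le\ e^{4\delta\beta}\,(1+N\cdot N^{-2})\ =\ N^{128/\kappa}\,(1+1/N).\qedhere
\]
\end{proof}

\end{document}
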